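\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand\A{{\mathbb A}}
\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\Qbar{\overline{\Q}}
\newcommand\Fbar{\overline{\mathbb F}}
\newcommand\Pc{\mathcal{P}^{cm}}
\newcommand\hhat{\hat h}
\renewcommand\phi{\varphi}
\newcommand\eps{\varepsilon}

\begin{document}

\title{Special curves and colliding critical orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove cases of the Zilber--Pink conjecture for curves over $\Qbar$ in the moduli space of polynomials. A general curve of quartic polynomials is either special or has only finitely many members satisfying two independent critical orbit relations. In every degree $2^k\ge4$, on every curve with dynamically independent critical points, the critical orbits all merge with prescribed time lags at only finitely many parameters. Such relations do not by themselves force small height. The proofs combine a $2$-adic lower bound for Galois orbits with a count of torsion points in B\"ottcher coordinates at all places of a number field.
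\end{abstract}

\maketitle

\section{Introduction}

Let $\Pc_d$ be the space of monic, centered polynomials of degree $d$ with marked critical points. Its points are the tuples $(c_1,\dots,c_{d-1},b)$ with $\sum c_i=0$, and
$$f(z)=b+d\int_0^z\prod_i(w-c_i)\,dw .$$
Baker and DeMarco \cite{BD} proposed a dynamical Andr\'e--Oort conjecture, in which the postcritically-finite (PCF) maps are the special points and the special subvarieties are cut out by critical orbit relations. For curves it was proved by Favre and Gauthier \cite{FG} for polynomials, and by Ji and Xie \cite{JX} for rational maps. In arithmetic geometry, Andr\'e--Oort is one case of the Zilber--Pink conjecture. The latter predicts that a curve lying in no proper special subvariety meets the union of \emph{all} special subvarieties of codimension at least $2$ in a finite set. This article concerns the dynamical form of that prediction. It first goes beyond Andr\'e--Oort in degree $4$, where the moduli space has dimension $3$.

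\subsection{Statement of main results}

Points $a_1,\dots,a_r$ are \emph{independent} for $f$ if the orbit of $(a_1,\dots,a_r)$ under $(f,\dots,f)$ is Zariski dense in $\A^r$, and \emph{dependent} otherwise. The \emph{rank} of $f$ is the dimension of the Zariski closure of the orbit of $(c_1,\dots,c_{d-1})$. The rank of an irreducible family is the rank of its generic member, over the function field. As in \cite{BD}, a subvariety is \emph{special} if its rank is at most its dimension.

Thus PCF maps have rank $0$, and the members of a special curve have rank at most $1$. A quartic has rank at most $1$ if, for instance,
$$f^{l}(c_1)=f^{m}(c_2)=f^{n}(c_3)$$
for some $l,m,n$, or if one critical point is preperiodic and the orbits of the other two collide.

\begin{theorem}\label{quartic}
Let $C$ be an irreducible curve, defined over $\Qbar$, in the space of quartics $z^4+\alpha z^2+\beta z+\gamma$. Assume that $f'$ is irreducible over $\Qbar(C)$, and that one of the following holds:
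\begin{enumerate}
\item[(a)] at each place at infinity, the three critical values have poles of the same order;
\item[(b)] some member of $C(\C)$ has one critical point landing on a repelling cycle and another escaping to infinity.
\end{enumerate}
Then $C$ has infinitely many members of rank at most $1$ if and only if $C$ is special. In case \emph{(b)}, $C$ is not special.
\end{theorem}

Irreducibility and (a) are conditions of general position. Condition (a) says that, in the weighted projective compactification, $C$ avoids one curve in the plane at infinity.

Theorem \ref{quartic} is deduced from the next result. The \emph{activity locus} of $c_i$ is the set of complex parameters near which $\{t\mapsto f_t^n(c_i(t))\}$ is not a normal family.

\begin{theorem}\label{main}
Let $d\ge4$ be a power of $2$, and let $C\subset\Pc_d$ be an irreducible curve, defined over $\Qbar$, whose critical points are independent.
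\begin{enumerate}
\item For any integers $k_1,\dots,k_{d-1}\geq 0$, only finitely many $f\in C$ satisfy
$$f^{n+k_1}(c_1)=f^{n+k_2}(c_2)=\dots=f^{n+k_{d-1}}(c_{d-1})$$
for some $n$. For each $\eps>0$, only finitely many $f\in C$ of rank at most $1$ have all their critical points of canonical height at least $\eps$.
\item Assume in addition:
\begin{itemize}
\item[(H)] for each $i$, the activity locus of $c_i$ contains a parameter at which either some critical point escapes to infinity, or all critical points other than $c_i$ are attracted to attracting cycles.
\end{itemize}
Then $C$ has only finitely many members of rank at most $1$. In particular, $C$ meets the union of all special curves in a finite set.
\end{enumerate}
\end{theorem}

Here is the plan for part (1). The parameters at which the orbits have merged by time $n$ form a set $S_n$ of size $O(d^n)$. A $2$-adic argument shows that a parameter first appearing in $S_n$ has degree at least a constant times $d^n$ (\S\ref{ramification}). On the other hand, the sum of the critical heights over $S_n$ is $o(d^n)$ (\S\ref{total}). The reason is that, wherever the critical points escape, a point of $S_n$ gives a torsion point on a transcendental curve in $\mathbb G_m^2$. Together, these estimates force the heights to tend to $0$, and then the theorem of Favre and Gauthier applies. For part (2) one must also treat sequences along which exactly one critical point has small height (\S\ref{mixed}).

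\subsection{Earlier work and the arithmetic analogy}

The conjecture of Zilber \cite{Zi} and Pink \cite{Pi} extends work of Bombieri, Masser and Zannier \cite{BMZ} on curves in tori. The modular counterpart of $\Pc_4$ is $Y(1)^3$. There, Habegger and Pila \cite{HP} treated the relations involving a CM point, and also two isogeny relations on asymmetric curves. The case of two isogeny relations on an arbitrary curve was settled only recently, by Papas \cite{Pa}. Theorem \ref{main}(1) for $d=4$ is the dynamical counterpart of that case.

The results of \cite{BD,FG,JX} concern parameters of small height. So do the results of Ghioca and Shadgar \cite{GS} on two marked points landing on a third. A relation $f^n(c_1)=f^n(c_2)$, however, makes two canonical heights equal without making them small. Even the boundedness of the height of such parameters is a conjecture, due to DeMarco, Ghioca, Krieger, Nguyen, Tucker and Ye \cite{DGKNTY}. For a fixed polynomial acting on $(\mathbb P^1)^n$, a variant of Zilber--Pink was proved by Ghioca and Nguyen \cite{GN}. We know of no earlier finiteness theorem for two critical collisions on a curve over $\Qbar$ in moduli space.

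Several ideas below are borrowed. Playing large Galois orbits against a count is the strategy of Pila and Zannier \cite{PZ}. The $p$-adic behavior of polynomials of $p$-power degree was exploited by Epstein \cite{Ep}, and $p$-adic degree bounds for collisions in $z^2+t$ appear in \cite{DGKNTY}. For a fixed polynomial, Schmidt \cite{Sc} studied colliding orbits through torsion points in B\"ottcher coordinates. Lemma \ref{mahler} uses Mahler's method; Xie \cite{Xi} proved related results for a fixed polynomial. The Galois argument in \S\ref{badfinite} adapts the one in \cite{La}. The rescaling in \S\ref{mixed} follows the study of smooth bifurcation loci in \cite{FG}.

\subsection{An example}

Let $f_t(z)=z^4-9z^2+tz+3$. Its derivative is irreducible, being linear in $t$. At $t=0$, the critical point $0$ maps to the fixed point $3$, of multiplier $54$. The other two critical points map to $-69/4$ and escape. By Theorem \ref{quartic}(b), there are only finitely many $t\in\C$ for which $f_t$ has at most one infinite critical grand orbit.

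\subsection{The general conjecture}

\begin{conjecture}\label{conj}
An irreducible curve in $\Pc_d$ of rank $d-1$ has only finitely many members of rank at most $d-3$.
\end{conjecture}

We do not prove this in full. For $d=4$ and curves over $\Qbar$, Theorem \ref{main} proves it under (H), and (H) is used only when exactly one critical height tends to $0$. For $d=8,16,\dots$ we treat the intersections with special curves, but not those with special subvarieties of larger dimension. Other degrees remain open.

\bigskip
\section{Heights and independence}\label{prelim}

In this section we recall the results on small points that we need, reduce dependence to collisions of orbits, and prove a transcendence lemma.

Until \S\ref{proofs}, $d$ and $C$ are as in Theorem \ref{main}. We replace $C$ by its normalization. The finitely many points added to obtain the smooth completion $\overline C$ are the \emph{points at infinity}. We fix a number field $K$ over which $C$ and these points are defined. A \emph{marked point} is an element $a\in K[C]$, and we write $a_n=f^n(a)$ when $a$ carries no other index.

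For a place $v$ of $K$, put $n_v=[K_v:\Q_v]/[K:\Q]$ and
$$G_{a,v}(t)=\lim_{n\to\infty} d^{-n}\log^+|a_n(t)|_v,\qquad R_v(t)=\max\{|c_i(t)|_v,\ |b(t)|_v^{1/d}\}.$$
The canonical height $\hhat_a(t)$ of $a(t)$ is the average of $\sum_v n_vG_{a,v}$ over the $K$-conjugates of $t$.

\subsection{Small points}

\begin{theorem}[Favre--Gauthier]\label{FG}
Let $a$ and $a'$ be marked points that are not preperiodic on $C$, and let $t_k\in C(\Qbar)$ be distinct.
\begin{enumerate}
\item $\hhat_a$ is a Weil height for an ample $\Q$-divisor on $\overline C$. In particular, $\hhat_a=O(\hhat_{a'}+1)$.
\item If $\hhat_a(t_k)\to0$, then the Galois orbits of the $t_k$ equidistribute in $C(\C)$ to a non-atomic measure whose support is the activity locus of $a$.
\item If $\hhat_a(t_k)\to0$ and $\hhat_{a'}(t_k)\to0$, then $a$ and $a'$ are dependent on $C$.
\end{enumerate}
\end{theorem}

Indeed, it is shown in \cite{FG} that $\hhat_a$ comes from a continuous semipositive adelic metric. This gives (1), and it gives (2) by the equidistribution theorem of Thuillier and Yuan. In (3), the two heights are proportional by Zhang's inequality and the arithmetic Hodge index theorem \cite{YZ}, and then \cite[Theorem B]{FG} supplies the relation.

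\subsection{Dependence and collisions}

Call $f$ \emph{exceptional} if it is conjugate to $z^d$ or to $\pm$ a Chebyshev polynomial. We use three results of Medvedev and Scanlon \cite[Proposition 2.21, Theorems 2.30 and 6.24]{MS} for non-exceptional $f$.
\begin{itemize}
\item[(MS1)] A dependent tuple of at least two points contains a dependent pair.
\item[(MS2)] An irreducible periodic subvariety for $(f,\dots,f,w^d)$ is the product of a periodic subvariety for $(f,\dots,f)$ and one for $w^d$.
\item[(MS3)] An irreducible $(f,f)$-periodic curve dominating both axes is the graph, in one direction or the other, of a polynomial commuting with an iterate of $f$.
\end{itemize}

\begin{lemma}\label{collide}
For all but finitely many $t\in C$, any two dependent, non-preperiodic critical points of $f_t$ have the same grand orbit.
\end{lemma}

\begin{proof}
Only finitely many members of $C$ are exceptional. For the others, the affine symmetries of the Julia set are the rotations by those $\zeta$ with $f(\zeta z)=\zeta^df(z)$ \cite{Be}, and such a $\zeta$ has order at most $d$. If one $\zeta\ne1$ occurred for infinitely many $t$, it would occur on all of $C$. Then $c_j=\zeta c_i$ for some $i\neq j$, contrary to independence.

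Similarly, if infinitely many $f_t$ were iterates $g^r$ with $r\geq 2$, so would the generic member be. A critical point of $g$ and its $g$-preimages are critical for $f$, which again contradicts independence.

For the remaining $t$, every polynomial with the same Julia set as $f_t$ is an iterate of $f_t$ \cite{SS}. Now apply (MS3).
\end{proof}

\subsection{B\"ottcher coordinates}

The B\"ottcher series $\phi_t(z)=z+O(1/z)$ has coefficients in $\Z[1/d!][c_i,b]$ and satisfies $\phi_t\circ f_t=\phi_t^d$. There are constants $A_v\geq1$, equal to $1$ for almost all $v$, such that $\phi_t$ converges and is injective on the forward-invariant \emph{B\"ottcher domain}
$$|z|_v>A_v\max\{1,R_v(t)\}.$$
There $\log|\phi_t|_v$ is the escape rate, and $|\phi_t(z)|_v=|z|_v$ if $v$ is finite; see \cite{DGKNTY,FG}. For $x,y$ in this domain,
\begin{equation}\label{torsion}
f^n(x)=f^n(y)\iff \big(\phi(y)/\phi(x)\big)^{d^n}=1 .
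\end{equation}

\begin{lemma}\label{mahler}
Let $x,y,z$ be independent marked points that lie in the B\"ottcher domain over an open disc $U\subset C(\C_v)$. Put
$$\psi_1=\phi(y)/\phi(x),\qquad \psi_2=\phi(z)/\phi(x).$$
Then no nontrivial monomial in $\psi_1^{\pm1},\psi_2^{\pm1}$ is equal on $U$ to an algebraic constant.
\end{lemma}

\begin{proof}
Suppose that $\phi(x)^{e_1}\phi(y)^{e_2}\phi(z)^{e_3}=\gamma$ on $U$, where $e\ne0$ and $\sum e_i=0$. If $\gamma$ is a root of unity, we may assume $\gamma=1$. In the variables $T=(1/x,1/y,1/z)$, the left side is $T^{-e}E(T)$, where $E\in K[C][[T]]$ has constant term $1$. So, with $T_n=(1/x_n,1/y_n,1/z_n)$,
$$E(T_n)=\gamma^{d^n}T_n^{\,e}\quad\text{on }U .$$
Write $e=\alpha-\beta$ with $\alpha,\beta\geq0$ of disjoint support, and let $B=T^\beta W-T^\alpha$. This polynomial is irreducible, and $B(T,E(T))$ has order $|\alpha|$ at $T=0$.

Let $L$ be large. By linear algebra there is a nonzero $Q\in K(C)[T,W]$, of degree at most $L$ in each of the four variables, such that $Q(T,E(T))$ has order at least $L^{4/3}$. Divide $Q$ by the highest possible power of $B$ and clear denominators. Now $B\nmid Q$, the coefficients lie in $K[C]$, and the order is at least $L^{4/3}-|\alpha|L$. The polynomial
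$$q(T,W)=T^{L\beta}Q(T,WT^e)$$
has degree $L'=O(L)$, and $q(T,1)\ne0$. Put
$$h_n=(x_ny_nz_n)^{L'}q(T_n,\gamma^{d^n}).$$

Choose an algebraic point $t_1\in U$ and a local parameter there, and enlarge $K$ so that these and $\gamma$ are defined over $K$. Then $h_n\in K[C]$. On a fixed small $v$-adic disc about $t_1$ we have $\|T_n\|\le e^{-\kappa d^n}$ for some $\kappa>0$. Hence, on that disc,
$$\log|h_n|_v\le\big(O(L)-\kappa L^{4/3}\big)d^n+O_L(1).$$
At every place $w$, on a fixed disc about $t_1$, we have the trivial bound $\log|h_n|_w\le O(Ld^n)+O_L(1)$. For almost all $w$, independently of $n$, the Taylor coefficients of $h_n$ are $w$-integral. The constants in the terms $O(L)$ and $O(Ld^n)$ do not depend on $L$ or $n$.

If $h_n\neq0$, its first nonzero Taylor coefficient has index at most its number of poles, which is $O(Ld^n)+O_L(1)$. Cauchy's inequalities for this coefficient then contradict the product formula, once $L$ and then $n$ are large.

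So $q(T_n,\gamma^{d^n})=0$ for all large $n$. If $\gamma=1$, this says that $x,y,z$ are dependent. Otherwise $\gamma$ has infinite orbit under $w^d$, and (MS2) gives the same conclusion.
\end{proof}

\bigskip
\section{Ramification at 2}\label{ramification}

In this section and the next we fix $k_1,\dots,k_{d-1}$, and we put $a_i=f^{k_i}(c_i)$ and
$$S_n=\{t\in C(\Qbar): f_t^n(a_1(t))=\dots=f_t^n(a_{d-1}(t))\},\qquad S=\bigcup_nS_n .$$
By independence, $\#S_n=O(d^n)$. For $t\in S$, let $n(t)$ be the least $n$ with $t\in S_n$. Increasing all the $k_i$ by the same amount does not change $S$, and it changes $n(t)$ by a bounded amount. We assume that all $k_i\ge1$. The goal of this section is the following bound.

\begin{prop}\label{galois}
There is $\kappa>0$ such that $[K(t):K]\ge\kappa\, d^{\,n(t)}$ for all $t\in S$.
\end{prop}

\subsection{Congruences}

Fix an embedding $\Qbar\subset\C_2$, and drop $v$ from the notation. For $0<j<d$, the coefficient of $z^j$ in $f$ is $d/j$ times a form of degree $d-j$ in the $c_i$ with integer coefficients, and $|d/j|\le|2|$. So if $|x|,|y|,|c_i|\le\rho$, then
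$$|f(x)-f(y)-(x-y)^d|\le|2|\,|x-y|\,\rho^{d-1}.$$
Put $\delta=|x-y|/\rho$ and $\delta'=|f(x)-f(y)|/\rho^d$. We get
\begin{equation}\label{contract}
\delta'=1\ \text{ if }\delta=1,\qquad\qquad \delta'\le\max\{\delta^d,|2|\delta\}.
\end{equation}
Taylor's formula at $y$ shows that
\begin{equation}\label{twin}
f(x)=f(y),\ x\ne y\quad\Longrightarrow\quad |d|\prod_i\frac{|y-c_i|}{\rho}\le\delta .
\end{equation}

\begin{lemma}[cf.\ \cite{Ep}]\label{values}
If $R>1$, then $\max_i|f(c_i)|=R^d$.
\end{lemma}

\begin{proof}
Scale $(c_i,b)$ so that $R=1$. If all $f(c_i)$ reduce to $0$, then $\bar c_i^{\,d}=-\bar b$ for all $i$, so the $\bar c_i$ are equal. They sum to $0$ and $d-1$ is odd. Hence they all vanish, and so does $\bar b$, contradicting $R=1$.
\end{proof}

\subsection{Quadratic discs}

Let $F$ be a polynomial with integral coefficients, let $c$ be an integral critical point, and suppose that $A=F''(c)/2\ne0$. In the coordinate $w=z-c$, the divided difference of $F$ is $A(w+w')$ plus terms of higher degree with integral coefficients. So any closed disc about $0$ of radius less than $|2A|$ carries an isometric involution $\iota$ with
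\begin{equation}\label{involution}
|F(c+w)-F(c+w')|=|A|\,|w-w'|\,|w'-\iota w|,\qquad |\iota w+w|\le|w|^2/|A| .
\end{equation}

We call a disc $B$ about $0$, of radius less than $|2|$, \emph{quadratic} for a map $g$ if $g(0)\in B$ and $B$ has an isometric involution $\iota$ fixing $0$ with
$$|g(w)-g(w')|=|w-w'|\,|w'-\iota w|,\qquad |\iota w+w|<|2w|\quad(w\ne0).$$
If $F(c)$ lies in the disc of \eqref{involution}, that disc is quadratic for $F$ in the coordinate $Aw$.

\begin{lemma}\label{disc}
Let $B$ be quadratic for $g$, and put $\theta=|g(0)|$. Let $(X_i)$ and $(Y_i)$ be orbits in $B$, where $X_0$ is a strict forward iterate of $0$. Suppose that $X_j\ne Y_j$ and $X_{j+1}=Y_{j+1}$. Then $\theta>0$ and $Y_j=\iota X_j$. With $P=|Y_0-g(0)|$, we have
$$P^{2^j}=|2|\theta,\qquad |Y_i|=P^{2^i}\quad(i<j).$$
Moreover, $|X_i-X_{i'}|\le\theta^{i}$ whenever $i'\ge i$.
\end{lemma}

\begin{proof}
Clearly $Y_j=\iota X_j$. If $\theta=0$, this gives $Y_j=0=X_j$, so $\theta>0$. Let $B_0=\{|w-g(0)|<|2|\theta\}$. Since $|g(w)-g(0)|=|w|^2$, the map $g$ sends $\{|w|\le\theta\}$ into $B_0$. On $B_0$ it multiplies distances by $|2|\theta$. This proves the last assertion.

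Put $P_i=|Y_i-g(0)|$. As $X_j\in B_0$, we have $P_j=|2|\theta$. If $P_i\le\theta$ for some $i<j$, then $Y_j\in B_0$, which is false. So for $i<j$ we have $P_i>\theta$, and hence $|Y_i|=P_i$ and $P_{i+1}=P_i^2$.
\end{proof}

\subsection{Reduction to a nearly periodic critical point}

Suppose that Proposition \ref{galois} fails. Then there is a sequence of distinct $t\in S$ with
$$e:=[K(t):\Q]=o(d^n),\qquad n=n(t).$$
The symbols $o$, $O$ and $\asymp$ refer to this sequence, and we pass to subsequences freely. By independence, the time at which any two of the $a_i$ merge tends to infinity.

An element of $K(t)$ of absolute value less than $1$ has absolute value at most $|2|^{1/e}$. Under the recursion \eqref{contract}, such a value of $\delta$ drops to $|2|$ within $\log_de+O(1)$ steps. After that it shrinks by a factor $|2|$ at each step. Since $n-\log_de\to\infty$, we obtain:
\begin{itemize}
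\item[($*$)] if the initial $\delta$ is less than $1$ and lies in $|K(t)|$, then after $n-1$ steps $\delta=o(1)$.
\end{itemize}
Choose $x,y$ among the $a_i$ with $x_{n-1}\ne y_{n-1}$.

Suppose first that $R(t)>1$. By Lemma \ref{values}, some critical point has escape rate $\log R$. The $a_i$ all have the same escape rate, so this rate exceeds $\log R$. Therefore $|x|=|y|>R$. Apply \eqref{contract} with $\rho=|y_j|$ at the $j$-th step. Since the orbits merge, the initial $\delta=|x/y-1|$ is less than $1$. By ($*$) and \eqref{twin}, some critical point $c$ satisfies $|y_{n-1}-c|=o(|y_{n-1}|)$. This is impossible, because $|y_{n-1}|>R\geq|c|$.

So $R(t)\le1$, and we take $\rho=1$. The reduction $\bar f=z^d+\bar b$ permutes $\Fbar_2$, and every point is periodic for it. The $a_i$ all have the same reduction; let $r=r(t)$ be its period. By ($*$) and \eqref{twin}, $y_{n-1}-c=o(1)$ for a critical point $c$, whose index we may assume fixed. By ($*$) applied to $y$ and $y_r$, we also have $y_{n-1+r}-y_{n-1}=o(1)$. As $f$ is $1$-Lipschitz on the unit disc,
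\begin{equation}\label{near}
f^r(c)-c=o(1).
\end{equation}
Put $g=f^r$. From now on, $x$ denotes the $a_i$ on the orbit of $c$, and $y,z$ denote two of the others.

\subsection{Bounded residual period}

Assume that $r$ is constant. The parameters lie in the affinoid $\{R\le1\}$. By \eqref{near}, they converge to a zero $t_*$ of the nonzero function $g(c)-c$. At $t_*$ the point $c$ is periodic, and by \eqref{contract} every critical orbit converges to its cycle. Let $u$ be a local parameter at $t_*$.

\emph{No other marked critical point is preperiodic at $t_*$.} Suppose one were. Then, for a fixed $s$, two of the points $f^s(a_i)$ would equal $c$ at $t_*$. Let $\pi(t)$ be the nearby fixed point of $g$, and let $\lambda(t)$ be its multiplier. Then $\lambda(t_*)=0$. Also $\lambda\not\equiv0$, because no critical point is periodic on $C$. The two points are within $O(|u|)$ of $\pi$, and each application of $g$ multiplies these distances by $O(|u|)$. After boundedly many steps, both points lie in $\{|w-\pi|<|\lambda|\}$, which $g$ maps injectively into itself. So they would merge in bounded time, a contradiction.

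It follows that $A=g''(c)/2$ is nonzero at $t_*$. In the coordinate $A(w-c)$ we therefore have a quadratic disc $B$ of fixed radius. For a suitable fixed $s$, the points $X_0=x_s$, $Y_0=y_s$ and $Z_0=z_s$ lie in $B$. Denote their $g$-orbits by $X_i,Y_i,Z_i$. Here $\theta=|A||g(c)-c|\asymp|u|^m$ for some $m\geq1$. So any fixed nonzero regular function has absolute value at least $\theta^{O(1)}$ along our sequence.

The numbers $|Y_0-g(0)|$ and $|Z_0-g(0)|$ are eventually constant and nonzero. Apply Lemma \ref{disc} to $Y$ and to $Z$, with indices $j$ and $j'$. Then $2^j\asymp\log(1/\theta)\to\infty$, and $j'-j$ is constant, say nonnegative. Replace $Z_0$ by $Z_{j'-j}$. Then $|Y_i|=|Z_i|$ for $i<j$, and
\begin{equation}\label{tooclose}
|Y_j-Z_j|=|\iota X_j-\iota X_{j'}|\le\theta^{j}.
\end{equation}

We now bound this distance from below. Put $\delta_i=|Y_i-Z_i|/|Y_i|\le1$. If $\delta_0=1$ at $t_*$, then $\delta_i=1$ for all $i<j$ along the sequence. In that case $|Y_j-Z_j|=|Y_{j-1}|^2=|2|\theta$.

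Otherwise, at $t_*$ we have $\delta_0<1$ and $\delta_{i+1}\le\delta_i\max\{\delta_i,|2|\}$. So $\delta_{i_0}<|2|$ for a fixed $i_0$, both at $t_*$ and along the sequence. For $i_0\le i<j$ it follows inductively that $\delta_i<|2|$ and $|Z_i-\iota Y_i|=|2Y_i|$. Thus
$$|Y_j-Z_j|=|Y_{i_0}-Z_{i_0}|\prod_{i_0\le i<j}|2Y_i|\ \ge\ |Y_{i_0}-Z_{i_0}|\cdot|2|^{j}\cdot|2|\theta\ \ge\ \theta^{O(1)} .$$
The last step uses that $Y_{i_0}-Z_{i_0}$ is a fixed function on $C$, nonzero by independence. In both cases we contradict \eqref{tooclose}.

\subsection{Unbounded residual period}

Assume now that $r\to\infty$. We may suppose that some coordinate function of $\Pc_d$ takes pairwise distinct residues along the sequence, and that the parameters converge to a point $\xi$ of the Berkovich curve. Then $\xi$ has type II, and each component of $\overline C^{an}\setminus\{\xi\}$ contains only finitely many of the parameters. All but finitely many of these components are open discs contained in $C^{an}$. Write $\|h\|=|h(\xi)|$. After discarding finitely many terms, we have
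\begin{equation}\label{maxprinciple}
|h(t)|\le\|h\|\quad\text{for \emph{all} } h\in\C_2[C].
\end{equation}
For each fixed $h\ne0$, we eventually have $|h(t)|=\|h\|>0$.

In particular $0<\|a_i-a_j\|<1$ for $i\neq j$. After increasing the $k_i$, we may assume that $\|a_i-a_j\|\le|d|^2$. Write $x=f^l(c)$, $m=\max k_i$ and $H=f^{r-l}$.

\emph{The map $H$ is nearly affine.} The residue class of $c_i$ is that of $x_{r-k_i}$. So for $0\le J<r-m$, the point $x_J$ is at distance $1$ from every critical point, and $|f'(x_J)|=|d|$. For $r-m\le J<r-l$, the distance from $x_J$ to the critical points is bounded below. Otherwise \eqref{near} would give $f^s(c_i)-c=o(1)$ for some fixed $i$ and $s\ge1$, although this function is nonzero. Hence $|H'(x)|\asymp|d|^r$.

Fix $J\geq0$, put $H_J=f^{r-l-J}$, and let $p,p'$ lie within distance $\sigma\le|d|^2$ of $x_J$. Taylor's formula, applied one step at a time, gives
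\begin{equation}\label{affine}
H_J(p)-H_J(p')=H_J'(x_J)(p-p')(1+E),\qquad |E|\le\sigma/|d|+o(1).
\end{equation}

\emph{The first return.} The function $A_0=(f^l)''(c)/2$ is nonzero on $C$, by independence. Apply \eqref{involution} to $f^l$ on a fixed small disc about $c$, and then apply \eqref{affine} to $H$. We find that this disc is quadratic for $g=H\circ f^l$, in the coordinate $A(w-c)$ with $A=H'(x)A_0$. Let $X_i,Y_i,Z_i$ be the $g$-orbits of $H(x),H(y),H(z)$ in this coordinate. Then $X_0=g(0)$. The differences $U=Y_0-X_0$ and $V=Z_0-X_0$ satisfy
$$|U|\asymp|V|\asymp|U-V|\asymp|d|^{2r}.$$
Lemma \ref{disc} gives $|U|^{2^j}=|2|\theta=|V|^{2^{j'}}$, and this forces $j=j'$. So $Y_j=\iota X_j=Z_j$. Since $Y_0\ne Z_0$, we have $j\ge1$, and $Z_i=\iota Y_i$ for some $i<j$.

For $s<j$ we have $|Y_s|\ge(|2|\theta)^{1/2}$, so $\theta=o(|Y_s|)$. Also $Y_s/A=o(1)$. Therefore, uniformly in $s<j$,
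$$Y_s=(Y_s-X_0)(1+o(1)),\quad Y_{s+1}-X_0=Y_s^2(1+o(1)),\quad \iota Y_s=-Y_s(1+o(1)),$$
and likewise for $Z$. These errors do not accumulate, by the ultrametric inequality. Hence
$$(V/U)^{2^i}=-1+o(1).$$
Now $|V/U-1|=\|z-y\|/\|y-x\|$ is constant, and the last display shows that it is less than $1$. If $i$ were unbounded, $(V/U)^{2^i}$ would tend to $1$. So we may assume that $i$ is constant, and that $V/U$ converges to a root of unity $\zeta\ne1$.

\emph{The second return.} Consider the regular functions
$$q_J=(z_J-x_J)-\zeta\,(y_J-x_J).$$
Fix $J$. The points $x_J,y_J,z_J$ are within $|d|^{J+2}$ of each other. By \eqref{affine}, the ratio $(z_J-x_J)/(y_J-x_J)$ differs from $V/U$ by at most $|d|^{J+1}+o(1)$. Passing to the limit along the sequence, we get $\|q_J\|\le|d|^{2J}$. By \eqref{maxprinciple},
\begin{equation}\label{upper}
|q_J(t)|\le|d|^{2J}\quad\text{for all }J\text{ and all }t\text{ in the sequence.}
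\end{equation}

On the other hand, put $w=H(y)-H(x)$, so that $|w|\asymp|d|^r$. We have shown that $H(x)-c=o(|w|)$ and $H(z)-H(x)=\zeta w(1+o(1))$. Applying $f^l$ gives
$$y_r-x_r=A_0w^2(1+o(1)),\qquad z_r-x_r=\zeta^2A_0w^2(1+o(1)).$$
Fix $L$. The next $L$ iterates avoid the residue classes of the critical points. They therefore multiply both differences by a common factor of absolute value $|d|^L$, up to $1+o(1)$. Thus
$$|q_{r+L}(t)|=|d|^L\,|A_0w^2|\,|\zeta^2-\zeta|\asymp|d|^{2r+L},$$
with constants independent of $L$. For large $L$ this contradicts \eqref{upper}. The proof of Proposition \ref{galois} is complete. \qed

\bigskip
\section{The total height of the collision parameters}\label{total}

We keep the notation of \S\ref{ramification}. Put $N=d^n$ and $(x,y,z)=(a_1,a_2,a_3)$. The functions $\psi_1,\psi_2$ are those of Lemma \ref{mahler}, formed with fixed iterates of $x,y,z$ when necessary. At a point of $S$, all the $a_i$ have the same escape rate at every place.

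\begin{prop}\label{height}
We have $\sum_{t\in S_n}\hhat_x(t)=o(N)$.
\end{prop}

Since $S_n$ is Galois stable, the sum equals $\sum_vn_v\sum_{t\in S_n}G_{x,v}(t)$. We estimate three ranges of places separately.

\subsection{The points at infinity}\label{infinity}

Let $P$ be a point at infinity, with local parameter $u$. Let $m_P>0$ be the largest of the pole orders of the $c_i$ and of $b^{1/d}$. By Lemma \ref{values}, the weighted homogeneous polynomials $f(c_i)$ have no common zero other than the origin. So some critical value has a pole of order $dm_P$ at $P$. Hence the largest pole order $e_P$ among the $a_i$ exceeds $m_P$.

Choose a finite set $\Sigma$ of places, containing those above $2$ and $\infty$, with the following properties for $v\notin\Sigma$. The function $G_{x,v}$ vanishes outside the residue discs $\{|u|_v<1\}$ of the points at infinity. The Laurent series of the $c_i$, $b$ and $a_i$ at those points have integral coefficients and unit leading coefficients. Finally $A_v=1$ and $v\nmid d!$.

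Suppose that some $a_i$ has pole order less than $e_P$. Then the escape rates of the $a_i$ are not all equal near $P$. So $S$ avoids a $v$-adic neighborhood of $P$ for every $v$, and it avoids the whole residue disc for $v\notin\Sigma$. We may ignore such $P$.

At each remaining $P$, the $\psi_i$ are power series in $K[[u]]$ with nonzero constant terms $\gamma_i$. They converge near $0$ at every place, and they have integral coefficients for $v\notin\Sigma$. By Lemma \ref{mahler}, no nontrivial monomial in them is constant. For $v\notin\Sigma$, we have $G_{x,v}=e_P\log|u|_v^{-1}$ on the residue disc.

\subsection{Places outside $\Sigma$}

Recall that distinct $2$-power roots of unity are distinct modulo an odd place.

Suppose that $\gamma_1$ and $\gamma_2$ are multiplicatively dependent. Then some monomial in $\psi_1,\psi_2$ has the form $1+\lambda u^m+\cdots$ with $\lambda\ne0$. Enlarge $\Sigma$ so that $\lambda$ is a unit outside it. At a point of $S$ in the residue disc, this monomial would be a $2$-power root of unity, by \eqref{torsion}, at distance $|u|_v^m\in(0,1)$ from $1$. So there is no such point.

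Suppose instead that $\gamma_1$ and $\gamma_2$ are multiplicatively independent. Write $\psi_1=\gamma_1+\lambda u^m+\cdots$, and again make $\lambda$ a unit outside $\Sigma$. At a point of $S_n$ in the residue disc, $\psi_1$ equals the unique $N$-th root of unity congruent to $\gamma_1$. So there are at most $m$ such points. At each of them $\psi_i^N=1$, whence $|\gamma_i^N-1|_v\le|u|_v$ for $i=1,2$. The total contribution of $P$ is therefore at most
$$me_P\sum_{v\notin\Sigma}n_v\min_{i=1,2}\log^+|\gamma_i^N-1|_v^{-1}.$$
For multiplicatively independent $\gamma_1,\gamma_2$, this sum is $o(N)$, by the theorem of Corvaja and Zannier on greatest common divisors \cite{CZ}.

\subsection{Finite places in $\Sigma$}\label{badfinite}

Fix such a place $v$ and $\eps>0$. We show that only finitely many $t\in S$ have $G_{x,v}(t)\ge\eps$. The contribution of $v$ is then at most $\eps\,\#S_n+O_\eps(1)$, and hence it is $o(N)$.

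On a small disc about a point at infinity, $\psi_1$ takes at most one value that is a $2$-power root of unity. So that disc contains only finitely many points of $S$. It remains to consider a compact set
$$X=\{R_v\le R_0;\ \ G_{x,v},G_{y,v},G_{z,v}\ge\eps\}$$
in the Berkovich curve over $\C_v$. Let $\Omega\supset X$ be the open set where $R_v<2R_0$ and the three escape rates exceed $\eps/2$. For suitable fixed iterates, $\psi_1^{\pm1}$ and $\psi_2^{\pm1}$ are bounded analytic functions on $\Omega$, defined over $K_v$.

The set $X$ meets only finitely many components of $\Omega$. Discard those that contain only finitely many points of $S\cap X$. What remains is Galois stable, and we suppose that it is nonempty. In each remaining component, choose an accumulation point $\xi\in X$ of $S\cap X$.

Let $\chi=\psi_1^{m_1}\psi_2^{m_2}$ with $(m_1,m_2)\ne0$. It takes $2$-power roots of unity as its values on $S$, so by Lemma \ref{mahler} it is nonconstant on each remaining component. Thus it takes each value only finitely often on $X$. Any sequence of distinct $2$-power roots of unity converges to the Gauss point. Therefore $\chi(\xi)$ is the Gauss point, and $|\chi-1|_v=1$ at $\xi$. On the other hand, $\log|\chi-1|_v\le O(|m_1|+|m_2|)$ on $\Omega$. By the Poisson--Jensen formula \cite{Th},
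\begin{equation}\label{jensen}
\#\{t\in X:\chi(t)=1\}=O(|m_1|+|m_2|),
\end{equation}
with a constant independent of $\chi$.

Now let $t\in S\cap X$, and let $M$ be the order of the torsion point $(\psi_1(t),\psi_2(t))$. It is a power of $2$. By the pigeonhole principle, $\chi(t)=1$ for some nontrivial $\chi$ with $|m_i|\le\sqrt M$. The same equation holds at every $K_v$-conjugate of $t$. The number of these conjugates is at least $[K_v(\mu_M):K_v]\gg M$. So \eqref{jensen} gives $M=O(\sqrt M)$, and $M$ is bounded. Since $\psi_1$ is nonconstant, $S\cap X$ is finite.

\subsection{Archimedean places}

Let $t_0\in\overline C(\C)$ be a point at infinity or a point with $G_{x,v}(t_0)>0$. We claim that some neighborhood of $t_0$ contains $O(N^{2/3})$ points of $S_n$.

We may assume that $t_0$ is an accumulation point of $S$. Then $\psi_1$ and $\psi_2$ are holomorphic and nonzero near $t_0$. By Lemma \ref{mahler}, no nontrivial monomial in them is constant. Put $\theta_j=\frac1{2\pi i}\log\psi_j$. The points of $S_n$ satisfy $(\theta_1,\theta_2)\in N^{-1}\Z^2$.

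Near $t_0$, the set where $\theta_1$ is real is a finite union of analytic arcs. On each arc, $\theta_2$ is real either at finitely many points or everywhere. In the second case, $(\theta_1,\theta_2)$ maps the arc with bounded multiplicity onto a compact analytic arc in $\R^2$. If the image lies in a line, it contains at most one rational point, since otherwise a monomial would be constant. If not, it is a finite union of strictly convex arcs. Each of these contains $O(N^{2/3})$ points of $N^{-1}\Z^2$, by Jarn\'ik's theorem \cite{Ja}. This proves the claim.

Near a point at infinity, we have $G_{x,v}=O(\log|u|^{-1})$ and $|\psi_1-\gamma_1|=O(|u|)$. An $N$-th root of unity different from the algebraic number $\gamma_1$ is at distance at least $N^{-O(1)}$ from it, by Baker's theorem \cite{Ba}. So $G_{x,v}=O(\log N)$ on $S_n$. By compactness, the contribution of $v$ is at most $\eps\,\#S_n+O_\eps(N^{2/3}\log N)$ for every $\eps>0$. This completes the proof of Proposition \ref{height}. \qed

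\bigskip
\section{One critical point of small height}\label{mixed}

This section contains the only use of (H).

\begin{prop}\label{small}
Assume \emph{(H)}. Fix iterates $a_2,\dots,a_{d-1}$ of $c_2,\dots,c_{d-1}$. There is no sequence of distinct $t_k\in C(\Qbar)$ such that $\hhat_{c_1}(t_k)\to0$ and such that, at each $t_k$, the points $a_2,\dots,a_{d-1}$ have a common image under some iterate of $f$.
\end{prop}

\begin{proof}
Suppose there is such a sequence. Let $\mathcal B$ be the activity locus of $c_1$. By Theorem \ref{FG}(2), $\mathcal B$ is perfect, and each of its points is a limit of distinct conjugates of the $t_k$. The orbits of $a_2,\dots,a_{d-1}$ merge at all these conjugates. Let $t_0\in\mathcal B$ be given by (H).

\emph{Case 1: the other critical points are attracted to attracting cycles at $t_0$.} The multipliers of these cycles do not vanish identically. So, moving $t_0$ within $\mathcal B$, we may assume that they are nonzero. For $t$ near $t_0$, the points $a_2$ and $a_3$ enter, in bounded time, small neighborhoods of these cycles on which $f_t$ is injective. If their orbits merge, they therefore merge in bounded time. This happens for only finitely many $t$, a contradiction.

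\emph{Case 2: a critical point escapes at $t_0$.} It is not $c_1$. By continuity, the escape rates of $a_2,\dots,a_{d-1}$ agree on $\mathcal B$, so all of them are positive at $t_0$. Replacing them by iterates, we may define $\psi=\phi(a_3)/\phi(a_2)$ near $t_0$. By \eqref{torsion} and independence, $\psi$ is nonconstant, and $|\psi|=1$ on $\mathcal B$. Moving $t_0$ within $\mathcal B$, we may assume that $\psi$ is injective near $t_0$. Then $\mathcal B$ is locally contained in a smooth arc.

By Montel's theorem, there are infinitely many $t_1\in\mathcal B$ near $t_0$ at which $c_1$ lands on a repelling cycle. We will show that $\psi(t_1)=\pm1$ for each of them, which is the desired contradiction.

Suppose that $f^m(c_1)$ is a repelling point of period $r$ at $t_1$. Let $\lambda(t)$ be the multiplier of its continuation. Let $\Pi_t$ be the corresponding entire linearizing map, so that $f_t^r(\Pi_t(s))=\Pi_t(\lambda(t)s)$. Since $c_1$ is not preperiodic on $C$, there are an integer $q\ge1$ and a local coordinate $\tau$ at $t_1$ with $f^m(c_1)=\Pi_t(\tau^q)$. Choose $\kappa_j$ with $\kappa_j^q=\lambda(t_1)^{-j}$, and put $\tau=\kappa_js$. Then
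$$f^{m+rj}(c_1)=\Pi_t\big(\lambda(t)^j\kappa_j^qs^q\big)\longrightarrow F(s):=\Pi_{t_1}(s^q),$$
locally uniformly for $s\in\C$.

Suppose that $F(s)$ is a repelling periodic point of $f_{t_1}$. By Hurwitz's theorem, there are $s_j\to s$ such that $c_1$ lands on a repelling cycle at $\tau=\kappa_js_j$. These parameters lie in $\mathcal B$, and hence on the smooth arc. Pass to a subsequence along which $\kappa_j/|\kappa_j|$ converges. It follows that all such $s$ lie on one line through $0$. Repelling points are dense in the Julia set $J$ of $f_{t_1}$, so $F^{-1}(J)$ lies on that line.

Bergweiler and Eremenko \cite{BE} proved that if the preimages of four points under a transcendental meromorphic function lie on a line, then the function maps that line into a circle or a line. So $J$ lies in a circle or a line $\ell$, and $f=f_{t_1}$ commutes with the reflection in $\ell$. If $\ell$ were a circle, its center would be totally invariant and no critical point would escape. So $\ell$ is a line.

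For $w\in J$, all roots of $f-w$ lie on $\ell$. Hence $\ell$ contains their barycenter $0$. By the Gauss--Lucas theorem, it also contains the critical points, and therefore their orbits. The function $\phi$ commutes with the reflection, because it is determined by its modulus and its normalization at infinity. So $\phi(a_2)$ and $\phi(a_3)$ lie on $\ell$. Thus $\psi(t_1)$ is real and of modulus $1$.
\end{proof}

\bigskip
\section{Proofs of Theorems \ref{main} and \ref{quartic}}\label{proofs}

\subsection{Proof of Theorem \ref{main}}

Fix the $k_i$, and suppose that $S$ is infinite. Choose $t\in S$ with $n=n(t)\to\infty$. All conjugates of $t$ lie in $S_n$. By Propositions \ref{galois} and \ref{height},
$$\hhat_{a_1}(t)\le\frac{1}{[K(t):K]}\sum_{t'\in S_n}\hhat_{a_1}(t')=\frac{o(d^n)}{\kappa\, d^n}\longrightarrow0 .$$
Since $\hhat_{a_2}(t)=\hhat_{a_1}(t)$, Theorem \ref{FG}(3) shows that $c_1$ and $c_2$ are dependent on $C$. This contradiction proves that $S$ is finite, which is the first assertion of (1).

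Now take an infinite sequence of distinct members of rank at most $1$. By Lemma \ref{collide}, we may assume that the non-preperiodic critical points of each member lie in one grand orbit. Each member then satisfies a nontrivial equation $f^m(c_i)=f^n(c_j)$, so it is defined over $\Qbar$. Pass to a subsequence along which each $\hhat_{c_i}$ either tends to $0$ or is bounded below by a positive constant. By Theorem \ref{FG}(3), at most one of them tends to $0$.

Let $c_i$ and $c_j$ have heights bounded below. A relation $f^m(c_i)=f^n(c_j)$ gives $d^{m-n}=\hhat_{c_j}/\hhat_{c_i}$. By Theorem \ref{FG}(1), $m-n$ is bounded. So, along a further subsequence, there are fixed iterates of all these critical points whose orbits merge.

If no height tends to $0$, this contradicts the finiteness of $S$, and the proof of (1) is complete. If exactly one height tends to $0$ and (H) holds, it contradicts Proposition \ref{small}. This proves (2). \qed

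\subsection{Proof of Theorem \ref{quartic}}

Let $C'$ be the normalization of a component of the preimage of $C$ in $\Pc_4$. Since $f'$ is irreducible, the Galois group of $C'\to C$ permutes the three critical points transitively. It is therefore also transitive on unordered pairs of them. By (MS1), either $C$ has rank $3$, or all pairs are dependent and $C$ is special. A special curve has infinitely many members of rank at most $1$. So it suffices to verify (H) when the rank is $3$, and to show that the rank is $3$ in case (b). By symmetry, (H) need only be checked for one critical point. Write $G_i$ for the complex escape rate of $c_i$.

In case (b), no critical point is preperiodic on $C'$. Otherwise all three would be, but one of them escapes at the given member. So the critical point that lands on a repelling cycle is active there, and (H) holds. If the pairs were dependent, (MS3) would make the functions $G_i$ positive multiples of one another. This fails at the given member, so the rank is $3$.

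In case (a), suppose that the rank is $3$ and that (H) fails. Then all three activity loci lie in the connectedness locus $M\subset C'(\C)$, which is compact and nonempty. The function $G_1-G_2$ is continuous, vanishes on $M$, and is harmonic off $M$. By (a) and \S\ref{infinity}, it is bounded near the points at infinity. So it vanishes identically.

Near a point at infinity, $\phi(f(c_2))/\phi(f(c_1))$ therefore has constant modulus, and so it is constant. Its value is a ratio of leading Laurent coefficients, which is algebraic. This contradicts Lemma \ref{mahler}. Hence (H) holds, and Theorem \ref{main}(2) applies. \qed

\bigskip
\end{document}
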